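\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\cube}{\{-1,1\}^n}
\DeclareMathOperator{\infl}{Inf}
\DeclareMathOperator{\jinfl}{JInf}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[The Servedio--Tan conjecture]{The Servedio--Tan conjecture for influences of variables and of sets of variables}
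\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The total influence of a Boolean function is the average number of pivotal variables, and its sensitivity $s$ is the largest number of them. Servedio and Tan conjectured in 2010 that the total influence of a monotone function is $o(s)$. We prove this conjecture, with the bound $O(s/\sqrt{\log s})$. More generally, for every fixed $d$ the joint influences of all $d$-sets of variables sum to $O(s^d/\sqrt{\log s})$.

Both results come from an inequality valid for every Boolean function and every bias, which bounds the linear Fourier coefficients in terms of the mean square size of certificates. It also shows that a monotone function with a DNF and a CNF of size $m$ is close to a junta on $m^{o(1)}$ variables.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon\cube\to\{-1,1\}$, and let $\bx$ be a uniformly random input. A variable $i\in[n]$ is \emph{pivotal} at $x$ if flipping $x_i$ changes the value of $f$. Its \emph{influence} $\infl_i(f)$ is the probability that it is pivotal at $\bx$, and the \emph{total influence} is $\infl(f)=\sum_i\infl_i(f)$. The \emph{sensitivity} $s(f)$ is the largest number of pivotal variables at a single input. We refer to \cite{OD14} for background.

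Two extensions of influence to a set $\bi\subseteq[n]$ will concern us. Tal \cite{Tal17} introduced
\[
\infl_\bi(f):=\sum_{\bj\supseteq\bi}\hat f(\bj)^2 .
\]
Przyby\l owski \cite{Prz24} introduced the \emph{joint influence} $\jinfl_\bi(f)$. This is the probability that, once the variables outside $\bi$ are fixed at random, the remaining function depends on each variable of $\bi$. He extended the Kahn--Kalai--Linial theorem \cite{KKL88} by showing that for $d\leq n$ some $d$-set $\bi$ has
\[
\jinfl_\bi(f)\geq\infl_\bi(f)\geq\frac1{10}\Big(\frac{\ln n}{n}\Big)^d\sum_{|\bj|\geq d}\hat f(\bj)^2 ,
\]
and that this is sharp up to a factor depending on $d$.

These theorems say how small influences can be. The present paper asks how large they can be. An average does not exceed a maximum, so $\infl(f)\leq s(f)$, and parity gives equality. For monotone functions this trivial bound was expected to have the wrong order. The following conjecture dates from 2010 and appears in O'Donnell's list of open problems \cite{OD12}.

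\begin{conjecture}[Servedio--Tan]\label{conj}
Monotone Boolean functions satisfy $\infl(f)=o(s(f))$ as $s(f)\to\infty$.
\end{conjecture}

The best examples recorded in \cite{OD12} have $\infl(f)\approx s(f)^{0.61}$. To our knowledge, no sublinear upper bound has been proved before.

\subsection{Earlier upper bounds}
A set $K\subseteq[n]$ is a \emph{certificate} for $f$ at $x$ if $f(y)=f(x)$ for every $y$ that agrees with $x$ on $K$. Nisan \cite{Nis91} observed that a monotone function has a certificate of size at most $s(f)$ at every input. So Conjecture~\ref{conj} is about monotone functions that have both a narrow DNF and a narrow CNF.

One of the two formulas is not enough. A DNF with $m$ terms has total influence $O(\log m)$ by a theorem of Boppana \cite{Bop97}, and the tribes function, which is monotone, attains this order.

The closest earlier result that uses both values of $f$ is due to O'Donnell and Servedio.

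\begin{theorem}[\cite{OS07}]
If $f$ is monotone and has a decision tree of depth $D$, then $\infl(f)\leq\sqrt D$.
\end{theorem}

Certificates of size $s$ give a decision tree of depth $s^2$ (see \cite{BI87}), and this is tight for monotone functions. The theorem therefore leads back to $\infl(f)\leq s(f)$.

For sets of variables, the work of Gopalan, Servedio, Tal and Wigderson \cite{GSTW16} gives $\sum_{|\bi|=d}\infl_\bi(f)=O_d(s(f)^d)$ for every $f$; see also \cite{Tal17,LTZ18}. Parity shows that this order is optimal in general.

\subsection{Main results}
We prove Conjecture~\ref{conj}.

\begin{theorem}\label{thm:mono}
Every non-constant monotone Boolean function $f$ with sensitivity $s$ satisfies
\[
\infl(f)\leq\frac{36\,s}{\sqrt{\log_2(2s)}} .
\]
\end{theorem}

The same saving holds for sets of any fixed size.

\begin{theorem}\label{thm:sets}
Let $d\geq1$. Every non-constant monotone Boolean function $f$ with sensitivity $s$ satisfies
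\[
\sum_{|\bi|=d}\jinfl_\bi(f)\leq\frac{36\cdot2^{d^2}s^d}{\sqrt{\log_2(2s)}} .
\]
The same bound holds for $\sum_{|\bi|=d}\infl_\bi(f)$ and for $\sum_{|\bi|=d}|\hat f(\bi)|$.
\end{theorem}

Both theorems follow from the next one, which needs neither monotonicity nor a worst-case bound on certificates. A \emph{certificate map} assigns to every input $x$ a certificate $K(x)$ for $f$ at $x$. We write $\EX_p$ for expectation when the bits are independent and equal to $+1$ with probability $p$. The derivative $\partial_if$ is defined in Section~\ref{sec:not}; for $p=\frac12$ its mean is $\hat f(\{i\})$.

\begin{theorem}\label{thm:main}
Let $0<p<1$ and $S\geq1$. Suppose that $f\colon\cube\to\{-1,1\}$ has a certificate map $K$ with $\EX_p|K(\bx)|^2\leq S^2$. Then
\[
\sum_{i=1}^n\big|\EX_p\,\partial_if\big|\leq\frac{9\,S}{p(1-p)\sqrt{\log_2(2S)}} .
\]
\end{theorem}

We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}. The other two theorems and the following corollary are derived in Section~\ref{sec:cons}.

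\begin{corollary}\label{cor}
Let $m\geq4$ and $0<\varepsilon<1$. Let $f$ be a monotone function that has a DNF with at most $m$ terms and a CNF with at most $m$ clauses. Then:
\begin{enumerate}[label=(\roman*)]
\item $\infl(f)=O\big(\log m/\sqrt{\log\log m}\big)$;
\item $f$ agrees, outside an $\varepsilon$-fraction of inputs, with a function of $m^{O(1/(\varepsilon\sqrt{\log\log m}))}$ variables;
\item all but $\varepsilon$ of the Fourier weight of $f$ lies on $m^{O_\varepsilon(\sqrt{\log\log m})}$ coefficients.
\end{enumerate}
\end{corollary}

Part (ii) needs both hypotheses. The address function shows that it fails without monotonicity, and tribes shows that it fails without the CNF. Part (iii) improves, for this class, Mansour's bound $m^{O_\varepsilon(\log\log m)}$ for DNFs \cite{Man95}.

We do not know whether Theorem~\ref{thm:mono} can be improved to $\infl(f)=O(s^{1-c})$ for some $c>0$. In Section~\ref{sec:ex} we prove such a bound under an additional assumption on the minimal certificates, and we give an example with $\infl(f)\geq s^{0.616}$. The gap between this example and Theorem~\ref{thm:mono} remains open.

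\section{Notations}\label{sec:not}

Monotone means increasing in each coordinate. Bold letters $\bi,\bj$ denote subsets of $[n]$, and $\hat f(\bi)$ is the Fourier coefficient under the uniform measure. For $y\in\{-1,1\}^\bi$, the input $x^{\bi\to y}$ is obtained from $x$ by overwriting the coordinates in $\bi$ with $y$. We put
\[
\partial_if(x):=\tfrac12\big(f(x^{i\to+1})-f(x^{i\to-1})\big)\in\{-1,0,1\}.
\]
Thus $i$ is pivotal at $x$ exactly when $\partial_if(x)\neq0$. For monotone $f$ we have $\partial_if\geq0$, so that
\begin{equation}\label{eq:monoinf}
\infl_i(f)=\EX_{1/2}\,\partial_if=\hat f(\{i\}).
\end{equation}

In Sections~\ref{sec:basic} and~\ref{sec:main} the bias $p$ is fixed, $q=1-p$, and $\bx$ has the $p$-biased distribution. In Sections~\ref{sec:cons} and~\ref{sec:ex} it is uniform.

A \emph{subcube} $Q$ is the set of inputs with prescribed values on some of the coordinates. The other coordinates are called \emph{free}. We write $\PP_Q$ and $\EX_Q$ for probability and expectation conditioned on $\bx\in Q$. Entropy $\HH$ is measured with natural logarithms, and $\HH_Q(f)$ is the entropy of $f(\bx)$ under $\PP_Q$. It is at most $\ln2$, and it vanishes if $f$ is constant on $Q$.

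\section{Basics of certificates and entropy}\label{sec:basic}

This section collects the elementary facts that the proof uses.

\subsection{Certificates}
A pivotal variable lies in every certificate. Hence every certificate map satisfies
\begin{equation}\label{eq:piv}
|\partial_if(x)|\leq\IND_{\{i\in K(x)\}} .
\end{equation}
We recall the proof of Nisan's observation. Here \emph{minimal} refers to inclusion.

\begin{lemma}[\cite{Nis91}]\label{lem:nisan}
Let $f$ be monotone and let $K$ be a minimal certificate at $x$. Then $x_i=f(x)$ for every $i\in K$, and $|K|\leq s(f)$.
\end{lemma}

\begin{proof}
By symmetry assume $f(x)=1$. Let $K'=\{i\in K\colon x_i=1\}$, and let $z$ be equal to $+1$ exactly on $K'$. Since $z$ agrees with $x$ on $K$, we have $f(z)=1$. By monotonicity $K'$ is a certificate at $x$, so $K'=K$.

If some $i\in K$ were not pivotal at $z$, monotonicity would make $K\setminus\{i\}$ a certificate at $x$. So all variables of $K$ are pivotal at $z$.
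\end{proof}

The next lemma is an averaged form of the standard fact that certificates for opposite values contradict each other.

\begin{lemma}\label{lem:cross}
Let $K$ be a certificate map, let $Q$ be a subcube with free set $F$, and put $\nu=\PP_Q(f=1)$. Then
\[
\sum_{i\in F}\PP_Q(i\in K)^2\geq4\nu(1-\nu).
\]
\end{lemma}

\begin{proof}
Let $x,y\in Q$ satisfy $f(x)=1$ and $f(y)=-1$. No input can agree with $x$ on $K(x)$ and with $y$ on $K(y)$. So $x_i\neq y_i$ for some $i\in K(x)\cap K(y)$, and this $i$ is free.

Put $a_i=\PP_Q(i\in K,\ f=1)$ and $b_i=\PP_Q(i\in K,\ f=-1)$. Drawing $x$ and $y$ independently from $\PP_Q$, we get
\[
\nu(1-\nu)\leq\sum_{i\in F}a_ib_i\leq\frac14\sum_{i\in F}(a_i+b_i)^2 . \qedhere
\]
\end{proof}

\subsection{Entropy}
The following lemma uses the argument of Impagliazzo, Moore and Russell \cite{IMR14} for the level-one inequality.

\begin{lemma}\label{lem:ent}
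Let $Q$ be a subcube with free set $F$, and suppose that $\nu=\PP_Q(f=1)$ lies in $(0,1)$. Draw $\bx$ from $\PP_Q$. Obtain $Q^*$ from $Q$ by fixing the coordinates in an independent, uniformly random subset $B$ of $F$ to their values in $\bx$. Then
\[
\HH_Q(f)-\EX\,\HH_{Q^*}(f)\geq\frac{p^2q^2}{\nu(1-\nu)}\sum_{i\in F}\big(\EX_Q\,\partial_if\big)^2 .
\]
\end{lemma}

\begin{proof}
All entropies are taken under $\PP_Q$. For fixed $B$, the expected loss of entropy is the mutual information between $f(\bx)$ and $\bx_B$. Since the bits are independent and entropy is subadditive, this equals
\[
\HH(\bx_B)-\HH(\bx_B\mid f)\geq\sum_{i\in B}\big(\HH(\bx_i)-\HH(\bx_i\mid f)\big).
\]
Put $m_i=\EX_Q\,\partial_if=\PP_Q(f=1\mid\bx_i=1)-\PP_Q(f=1\mid\bx_i=-1)$. Bayes' formula gives
\[
\PP_Q(\bx_i=1\mid f=1)=p+\frac{pq\,m_i}{\nu},\qquad
\PP_Q(\bx_i=1\mid f=-1)=p-\frac{pq\,m_i}{1-\nu}.
\]
The quantity $\HH(\bx_i)-\HH(\bx_i\mid f)$ is the average relative entropy of these two conditional laws with respect to the law of $\bx_i$. By Pinsker's inequality it is at least
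\[
2\nu\Big(\frac{pq\,m_i}{\nu}\Big)^2+2(1-\nu)\Big(\frac{pq\,m_i}{1-\nu}\Big)^2=\frac{2p^2q^2m_i^2}{\nu(1-\nu)} .
\]
Finally, each $i\in F$ belongs to $B$ with probability $\frac12$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We reveal the bits of $\bx$ in about $\log_2S$ rounds. A round first reveals every variable whose linear coefficient is small compared with its chance of lying in the certificate. The coefficients lost in this way can be charged to the certificate at a low rate. The round then reveals half of the remaining variables at random. These variables have large coefficients, and Lemmas~\ref{lem:cross} and~\ref{lem:ent} show that revealing them removes a definite amount of entropy from $f$. Since $f$ has at most $\ln 2$ of entropy, it usually becomes constant before the rounds run out.

Choosing queries according to a distribution of certificates is a familiar device in decision tree complexity; see \cite{Smy02,HJR16}. The point here is to alternate such queries with random restrictions. This makes the intersection property of certificates available at each of $\log_2S$ scales, with one entropy budget shared by all of them.

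Choose signs $\sigma_i$ so that $g_i:=\sigma_i\partial_if$ has $\EX g_i=|\EX\,\partial_if|$. Our task is to bound $\sum_i\EX g_i$. If $S<2$, the theorem follows from \eqref{eq:piv}, so we assume $S\geq2$.

\begin{defn}
Let $\theta>0$. A free coordinate $i$ of a subcube $Q$ is \emph{$\theta$-weak} if
\[
\EX_Q\,g_i\leq\theta\,\PP_Q(i\in K).
\]
\end{defn}

\subsection{The exploration}
Fix an integer $T\leq\log_2S$ and positive thresholds $\lambda_0,\ldots,\lambda_{T-1}$, all to be chosen later. Let $B_0,\ldots,B_{T-1}$ be uniformly random subsets of $[n]$, independent of each other and of $\bx$.

At the start no coordinate is revealed. The \emph{current subcube} consists of the inputs that agree with $\bx$ on the coordinates revealed so far. Round $t$, for $0\leq t<T$, has two stages.
\begin{enumerate}[label=(\alph*)]
\item As long as the current subcube has a $\lambda_t$-weak coordinate, reveal the smallest one and update the subcube.
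\item Reveal all free coordinates that belong to $B_t$.
\end{enumerate}

Let $Q_t$ be the subcube at the start of round $t$, with $Q_T$ the final one, and let $F_t$ be its free set. Let $D_t$ be the set revealed in stage (a) of round $t$. Then
\[
F_0=[n],\qquad F_{t+1}=(F_t\setminus D_t)\setminus B_t .
\]
Let $A_t$ be the event that $f$ is not constant on $Q_t$. These events decrease with $t$.

Each choice of a coordinate depends only on the bits already revealed and on the sets $B_t$ already used. So, conditionally on the history up to any moment, $\bx$ has distribution $\PP_Q$, where $Q$ is the current subcube.

\begin{prop}\label{prop:tele}
Let $0\leq a\leq b\leq T$, and let $w_1,\ldots,w_n$ be real random variables determined by $\bx,B_0,\ldots,B_{a-1}$. Then
\[
2^a\,\EX\sum_{i\in F_a}w_i=\sum_{t=a}^{b-1}2^t\,\EX\sum_{i\in D_t}w_i+2^b\,\EX\sum_{i\in F_b}w_i .
\]
\end{prop}

\begin{proof}
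For $t\geq a$, the set $B_t$ is independent of $(F_t,D_t,w_1,\ldots,w_n)$. Therefore
\[
2\,\EX\sum_{i\in F_{t+1}}w_i=\EX\sum_{i\in F_t}w_i-\EX\sum_{i\in D_t}w_i .
\]
Multiply by $2^t$ and sum over $a\leq t<b$.
\end{proof}

\begin{prop}\label{prop:size}
For $0\leq t\leq T$ we have
\[
2^t\,\EX\big[\IND_{A_t}\,|F_t\cap K(\bx)|\big]\leq S\sqrt{2\,\PP(A_t)} .
\]
\end{prop}

\begin{proof}
The size of $F_t\cap K(\bx)$ is at most $N:=|K(\bx)\setminus(B_0\cup\dots\cup B_{t-1})|$. Given $\bx$, the variable $N$ is binomial with parameters $|K(\bx)|$ and $2^{-t}$. Since $2^t\leq S$,
\[
\EX(2^tN)^2\leq\EX|K(\bx)|^2+2^t\,\EX|K(\bx)|\leq2S^2 .
\]
The claim follows by the Cauchy--Schwarz inequality.
\end{proof}

The next two propositions describe the two stages of a round.

\begin{prop}\label{prop:weak}
For $0\leq t<T$ we have
\[
\EX\sum_{i\in D_t}g_i(\bx)\leq\lambda_t\,\EX\big[\IND_{A_t}\,|D_t\cap K(\bx)|\big].
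\]
\end{prop}

\begin{proof}
Outside $A_t$ we have $g_i(\bx)=0$ for every $i\in F_t$. So we may insert the factor $\IND_{A_t}$ on the left-hand side.

Let $E_{k,i}$ be the event that $A_t$ holds and that $i$ is the $k$-th coordinate revealed in stage (a) of round $t$. This event is determined by the history before that coordinate is revealed. On it, $i$ is $\lambda_t$-weak in the current subcube. Conditioning on that history gives
\[
\EX\big[\IND_{E_{k,i}}\,g_i(\bx)\big]\leq\lambda_t\,\EX\big[\IND_{E_{k,i}}\IND_{\{i\in K(\bx)\}}\big].
\]
Now sum over $k$ and $i$.
\end{proof}

\begin{prop}\label{prop:drop}
Put $h_t=\EX\,\HH_{Q_t}(f)$ and $\kappa=2pq$. For $0\leq t<T$ we have
\[
h_t-h_{t+1}\geq\kappa^2\lambda_t^2\,\PP(A_{t+1}).
\]
\end{prop}

\begin{proof}
Let $Q$ be the subcube at the end of stage (a) of round $t$, and let $F$ be its free set. Conditioning reduces entropy, so $\EX\,\HH_Q(f)\leq h_t$.

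Condition on the history up to this moment. If $f$ is constant on $Q$, stage (b) leaves the entropy equal to zero. Otherwise $\nu=\PP_Q(f=1)$ lies in $(0,1)$. No coordinate of $Q$ is $\lambda_t$-weak, so Lemma~\ref{lem:cross} gives
\[
\sum_{i\in F}\big(\EX_Q\,\partial_if\big)^2\geq\lambda_t^2\sum_{i\in F}\PP_Q(i\in K)^2\geq4\lambda_t^2\,\nu(1-\nu).
\]
By Lemma~\ref{lem:ent}, stage (b) then lowers the expected entropy by at least $4p^2q^2\lambda_t^2=\kappa^2\lambda_t^2$. The event that $f$ is not constant on $Q$ contains $A_{t+1}$, and the claim follows.
\end{proof}

\subsection{The choice of thresholds}
We group the rounds into phases of geometrically decreasing length, and raise the threshold from each phase to the next.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $J\geq0$ be the largest integer with $2^{J+1}\leq\log_2(2S)$. It exists because $S\geq2$, and it satisfies
\begin{equation}\label{eq:J}
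2^{-J/2}\leq\frac{2}{\sqrt{\log_2(2S)}} .
\end{equation}
Put $t_0=0$ and $t_{j+1}=t_j+2^{J-j}$ for $0\leq j\leq J$. Take $T=t_{J+1}=2^{J+1}-1$, so that $T\leq\log_2S$. Phase $j$ consists of the rounds $t_j\leq t<t_{j+1}$, and in these rounds we use
\[
\lambda_t=\theta_j:=4\kappa^{-1}2^{-(J-j)/2}.
\]

Sum Proposition~\ref{prop:drop} over phase $j$. Since the events $A_t$ decrease,
\[
16\,\PP(A_{t_{j+1}})=2^{J-j}\kappa^2\theta_j^2\,\PP(A_{t_{j+1}})\leq h_{t_j}\leq\PP(A_{t_j}).
\]
Hence $\PP(A_{t_j})\leq16^{-j}$ for $0\leq j\leq J+1$. Proposition~\ref{prop:size} now gives, for the same range of $j$,
\begin{equation}\label{eq:phase}
2^{t_j}\,\EX\big[\IND_{A_{t_j}}|F_{t_j}\cap K(\bx)|\big]\leq\sqrt2\,S\,4^{-j}.
\end{equation}

By Proposition~\ref{prop:tele} with $a=0$, $b=T$ and $w_i=g_i(\bx)$,
\begin{equation}\label{eq:split}
\sum_{i=1}^n\EX g_i=\sum_{t=0}^{T-1}2^t\,\EX\sum_{i\in D_t}g_i(\bx)+2^T\,\EX\sum_{i\in F_T}g_i(\bx).
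\end{equation}
In the last term, $g_i(\bx)$ vanishes outside $A_T$. By \eqref{eq:piv} and \eqref{eq:phase}, this term is at most $\sqrt2\,S\,4^{-(J+1)}$.

For the rounds of phase $j$ we use Proposition~\ref{prop:weak} and the inclusion $A_t\subseteq A_{t_j}$. We then apply Proposition~\ref{prop:tele} with $a=t_j$, $b=t_{j+1}$ and the non-negative weights $w_i=\IND_{A_{t_j}}\IND_{\{i\in K(\bx)\}}$. Together with \eqref{eq:phase} this yields
\begin{align*}
\sum_{t=t_j}^{t_{j+1}-1}2^t\,\EX\sum_{i\in D_t}g_i(\bx)
&\leq\theta_j\sum_{t=t_j}^{t_{j+1}-1}2^t\,\EX\big[\IND_{A_{t_j}}|D_t\cap K(\bx)|\big]\\
&\leq\theta_j\,2^{t_j}\,\EX\big[\IND_{A_{t_j}}|F_{t_j}\cap K(\bx)|\big]
\leq\sqrt2\,S\,\theta_j4^{-j}.
\end{align*}

Insert these bounds into \eqref{eq:split}. Since $\kappa\leq\frac12$, we have $4^{-(J+1)}\leq2^{-J/2}/(8\kappa)$, and so
\[
\sum_{i=1}^n\EX g_i\leq\frac{\sqrt2\,S\,2^{-J/2}}{\kappa}\Big(\frac{4}{1-2^{-3/2}}+\frac18\Big)\leq\frac{9\,S\,2^{-J/2}}{\kappa}.
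\]
The theorem follows from \eqref{eq:J} and $\kappa=2pq$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:mono} and~\ref{thm:sets}}\label{sec:cons}

From now on the measure is uniform.

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Let $K(x)$ be a minimal certificate at $x$. By Lemma~\ref{lem:nisan}, Theorem~\ref{thm:main} applies with $S=s$ and $p=\frac12$. By \eqref{eq:monoinf}, its left-hand side is $\infl(f)$.
\end{proof}

To pass to sets, we count jointly pivotal sets by adding one variable at a time. The argument is in the spirit of the encodings in \cite{GSTW16}. For Tal's influences, a comparable reduction also follows from \cite{LTZ18}.

\begin{prop}\label{prop:sets}
Suppose that $f$ has a certificate map $K$ with $|K(x)|\leq s$ for all $x$. Then for every $d\geq1$,
\[
\sum_{|\bi|=d}\jinfl_\bi(f)\leq2^{d^2}s^{d-1}\infl(f).
\]
\end{prop}

\begin{proof}
Call $\bi$ \emph{full} at $x$ if the function $y\mapsto f(x^{\bi\to y})$ depends on each of its variables. For $\bj\subseteq[n]$ put
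\[
N(x,\bj)=\bigcup_{y\in\{-1,1\}^\bj}K(x^{\bj\to y}),\qquad\text{so that}\quad|N(x,\bj)|\leq2^{|\bj|}s .
\]

We claim that if $\bi$ is full at $x$ and $\bj\subsetneq\bi$, then $N(x,\bj)$ meets $\bi\setminus\bj$. Suppose not, and take any $y\in\{-1,1\}^\bi$. The inputs $x^{\bi\to y}$ and $x^{\bj\to y_\bj}$ differ only on $\bi\setminus\bj$, which avoids the certificate of the second one. So $f$ takes the same value at both. Thus $f(x^{\bi\to y})$ depends only on $y_\bj$, contradicting fullness.

By the claim, a full $d$-set containing $i$ can be grown from $\{i\}$ by repeatedly adding an element of $N(x,\bj)$ to the current set $\bj$. For given $x$ and $i$, the number of such sets is therefore at most
\begin{equation}\label{eq:count}
\prod_{k=1}^{d-1}2^ks=2^{d(d-1)/2}s^{d-1}.
\end{equation}

Whether $\bi$ is full at $x$ does not depend on $x_\bi$. If it is full and $i\in\bi$, then $i$ is pivotal at two or more of the $2^d$ inputs $x^{\bi\to y}$. Hence
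\[
\jinfl_\bi(f)\leq2^{d-1}\,\PP(\bi\text{ is full at }\bx\text{ and }i\text{ is pivotal at }\bx).
\]
Sum this over all $d$-sets $\bi$ and all $i\in\bi$. By \eqref{eq:count},
\[
d\sum_{|\bi|=d}\jinfl_\bi(f)\leq2^{d-1+d(d-1)/2}s^{d-1}\infl(f)\leq2^{d^2}s^{d-1}\infl(f). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
The bound for joint influences follows from Lemma~\ref{lem:nisan}, Proposition~\ref{prop:sets} and Theorem~\ref{thm:mono}.

For the other two sums we argue as in \cite{Prz24}. Let $\partial_\bi f(x)$ be the top Fourier coefficient of $y\mapsto f(x^{\bi\to y})$. It lies in $[-1,1]$, and it vanishes unless $\bi$ is full at $x$. Its mean is $\hat f(\bi)$ and its mean square is $\infl_\bi(f)$. So both $|\hat f(\bi)|$ and $\infl_\bi(f)$ are at most $\jinfl_\bi(f)$.
\end{proof}

For the corollary we need two known results on functions of small total influence.

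\begin{theorem}\label{thm:known}
Let $f$ be a Boolean function, let $I=\infl(f)$ and let $0<\varepsilon<1$.
\begin{enumerate}[label=(\alph*)]
\item \textup{(Friedgut \cite{Fri98})} Outside an $\varepsilon$-fraction of inputs, $f$ agrees with a function of $2^{O(I/\varepsilon)}$ variables.
\item \textup{(Kelman, Kindler, Lifshitz, Minzer and Safra \cite{KKLMS20})} All but $\varepsilon$ of the Fourier weight of $f$ lies on $2^{O_\varepsilon(I\log(2+I))}$ coefficients.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor}]
If $f(x)=1$, let $K(x)$ be the set of variables of a satisfied term. Otherwise let it be the set of variables of a falsified clause. A union bound gives $\PP(|K(\bx)|\geq k)\leq2m\,2^{-k}$. With $L=\lceil\log_2(2m)\rceil$ we get
\[
\EX\big(|K(\bx)|-L\big)_+^2\leq\sum_{k\geq1}(2k-1)2^{-k}=3 .
\]
So Theorem~\ref{thm:main} applies with $S=\log_2m+4$, which together with \eqref{eq:monoinf} proves (i). Parts (ii) and (iii) follow from (i) and Theorem~\ref{thm:known}.
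\end{proof}

\section{Power savings and examples}\label{sec:ex}

We finish with two observations on the possible improvement of Theorem~\ref{thm:mono}. The first gives a power saving when the minimal certificates at a typical input cover few variables altogether.

Let $f$ be monotone. Let $U_+(x)$ be the union of all minimal certificates at $x$ if $f(x)=1$, and the empty set otherwise. Define $U_-(x)$ in the same way for the value $-1$, and put $u_\pm=\EX|U_\pm(\bx)|$.

\begin{prop}\label{prop:harris}
Every monotone $f$ satisfies $\infl(f)^3\leq4u_+u_-$.
\end{prop}

\begin{proof}
Put $\alpha_i=\PP(i\in U_+(\bx))$ and $\beta_i=\PP(i\in U_-(\bx))$, and consider the events
\[
E_i^+=\{x\colon i\in U_+(x^{i\to+1})\},\qquad E_i^-=\{x\colon i\in U_-(x^{i\to-1})\}.
\]
By Lemma~\ref{lem:nisan}, $E_i^+$ is increasing and has probability $2\alpha_i$, while $E_i^-$ is decreasing and has probability $2\beta_i$. Both occur whenever $i$ is pivotal. An increasing and a decreasing event are non-positively correlated by Harris' inequality \cite{Har60}, so $\infl_i(f)\leq4\alpha_i\beta_i$.

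By \eqref{eq:monoinf} and Parseval's identity, $\sum_i\infl_i(f)^2\leq1$. H\"older's inequality now gives
\[
\infl(f)\leq\sum_i\big(4\alpha_i\beta_i\infl_i(f)^2\big)^{1/3}\leq(4u_+u_-)^{1/3}. \qedhere
\]
\end{proof}

In particular, if $u_+u_-\leq s(f)^{3-c}$, then $\infl(f)=O(s(f)^{1-c/3})$. So a function whose total influence is nearly linear in $s(f)$ must have minimal certificates that together cover far more than $s(f)$ variables on average.

The second observation shows how far the exponent could possibly drop. Iterated constructions of this kind are standard; compare \cite{OS07,OD12}.

\begin{example}
Identify seven variables with the points of the Fano plane, and let $f_1(x)=1$ when $x$ equals $+1$ on some line. The numbers of such inputs with $3,4,5,6,7$ positive coordinates are $7,28,21,7,1$. They add up to $64$, which is half of all inputs. Any two lines meet, so $f_1(x)$ and $f_1(-x)$ cannot both equal $1$. It follows that $f_1(-x)=-f_1(x)$. Thus every input is constant on some line, and this line is a certificate. By \eqref{eq:monoinf},
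\[
\infl(f_1)=\EX\Big[f_1(\bx)\sum_i\bx_i\Big]=\frac{-7+28+63+35+7}{64}=\frac{63}{32}.
\]

Let $f_{k+1}$ be $f_1$ applied to seven copies of $f_k$ on disjoint sets of variables. Each $f_k$ is monotone and balanced, so total influences multiply and $\infl(f_k)=(63/32)^k$. Certificates compose as well, so $s(f_k)\leq3^k$. Therefore
\[
\infl(f_k)\geq s(f_k)^{\log_3(63/32)}\geq s(f_k)^{0.616}.
\]
\end{example}

\end{document}
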